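\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title[Unramified extensions with arbitrary Galois group]{Unramified extensions with arbitrary Galois group $G$ over number fields of degree $O(|G|)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite group $G$ is the Galois group of an everywhere unramified extension of infinitely many number fields of degree $O(|G|)$. Up to the constant, this is the bound which one would deduce from a positive solution of the inverse Galois problem over $\Q$. To our knowledge, no polynomial bound valid for all finite groups was known before, even with ramification allowed.
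\end{abstract}

\maketitle

\section{Introduction and main results}

We study how large a number field has to be in order to carry an unramified extension with a prescribed Galois group. For a finite group $G$, let $d(G)$ be the least degree of a number field having a $G$-extension unramified at all finite and infinite primes. Fr\"ohlich \cite{Fr} proved that such a field exists. One expects $d(G)=2$ for all $G\ne 1$ (cf.\ \cite[Question 1]{KNS}), but this is open even for abelian groups, and much work has gone into upper bounds.

Good bounds are available once $G$ has been realized over $\Q$. A tamely ramified realization gives $d(G)\le \exp(G)$, by Abhyankar's lemma. An arbitrary realization $L/\Q$ gives $d(G)\le |G|$, by base change to a field of degree $|G|$ which is linearly disjoint from $L$ and has the same completions as $L$ at the ramified primes. See \cite{Kim} and \cite{K1} for solvable groups, and \cite{KNS} for several almost simple groups and wreath products.

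Far less is known for arbitrary groups. Embedding $G$ into $A_n$ and using the unramified $A_n$-extensions of quadratic fields of Uchida \cite{U70} and Yamamoto \cite{Yam}, one gets $d(G)\le n!/|G|$. Riemann's existence theorem leads to a bound $|G|^{r+O(1)}$, where $r$ is the number of generators of $G$. Neither bound is polynomial in $|G|$, which leaves the following problem.

\begin{question}
Is $d(G)$ bounded by a fixed power of $|G|$? Is every finite group $G$ at least a Galois group, with arbitrary ramification, over a number field of such a degree?
\end{question}

We answer both questions, with exponent $1$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every finite group $G$, infinitely many number fields of degree at most $C|G|$ have an everywhere unramified Galois extension with group $G$.
\end{theorem}

Theorem \ref{thm:precise} gives a sharper version, over any base field and with a power saving on the nonabelian composition factors. Both statements rely on the classification of finite simple groups. We deduce them from an explicit bound whose proof does not.

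To state it, fix for each nonabelian finite simple group $S$ generators $y,x_1,\dots,x_r$ of $\Aut(S)$, with $r\ge1$, and put
\[
e_S=\operatorname{lcm}(\operatorname{ord}x_1,\dots,\operatorname{ord}x_r),\qquad c_S=\prod_{i=1}^r |x_i^{\Aut(S)}|.
\]
Here $x^{\Aut(S)}$ is the conjugacy class of $x$. The generator $y$ enters neither quantity. Define the \emph{weight} of a chief factor $N$ of a finite group by
\[
w(N)=\begin{cases}
p & \text{if } |N|\in\{p,p^2\},\ p \text{ prime},\\
p^2 & \text{if } |N|=p^a,\ p \text{ prime},\ a\ge 3,\\
e_S\,(2|\Out(S)|)^n & \text{if } N\cong S^n,\ S\text{ nonabelian simple}.
\end{cases}
\]

\begin{theorem}\label{thm:general}
Let $k$ be a number field and $G$ a finite group. There are infinitely many extensions $K/k$ which have an everywhere unramified $G$-extension and satisfy
\[
[K:k]\le 2\prod_S e_Sc_S\cdot\prod_N w(N).
\]
Here $S$ runs through the isomorphism types of nonabelian composition factors of $G$, each taken once, and $N$ runs through the factors of a chief series of $G$.
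\end{theorem}

\section{Some further motivation}

A direct application of Riemann's existence theorem costs a factor of up to $|G|$ for each generator of $G$. It is therefore natural to climb a chief series instead, enlarging the base field at every step. For a linear bound, the step belonging to a chief factor $N$ may cost no more than $|N|$, and this has to include the removal of all new ramification.

For abelian $N$ the tools are classical. An unramified extension has no local obstructions to embedding problems, and the global obstruction disappears after a small base change. The idea of absorbing the ramification of a solvable tower into the base field appears, e.g., in \cite{U82} and \cite{Kim}.

The case $N\cong S^n$ is more delicate. Most simple groups are not known to be Galois groups over $\Q$. Moreover, the part of the tower already built prescribes an outer action on $N$, which the new layer has to match. We avoid the matching by realizing the larger group $\Aut(S)^n\rtimes G/N$, which contains $G$ with index $|\Out(S)|^n$. All that is needed for this is one function field extension with group $\Aut(S)$, and its field of definition has to be adjoined only once, however often $S$ occurs in $G$.

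It remains to keep that field of definition small, and to control the ramification in specializations. We place the generator $y$ at the branch point $t=0$, and specialize at values which are close to $0$ at the bad primes and are units at all other primes. In this way neither the class size nor the order of $y$ contributes to the degree. Since $y$ is free, we can let it account for the field automorphisms of $S$, and choose the other generators in small conjugacy classes.

\section{Prerequisites}

The absolute Galois group of a field $K$ is denoted by $G_K$. The base fields in our induction will be totally imaginary, so that infinite primes play no role.

\subsection{Removing tame ramification}
The following is standard, cf.\ \cite[Lemma 2.1]{KNS}.

\begin{lemma}\label{lem:abh}
Let $K$ be a totally imaginary number field and $L/K$ a tamely ramified $G$-extension whose ramification indices divide $e$. Then some extension of $K$ of degree $e$ has an unramified $G$-extension.
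\end{lemma}
\begin{proof}
Choose $a\in K$ of valuation $1$ at each prime ramified in $L$, and at one further prime $v$. Then $K'=K(\sqrt[e]{a})$ has degree $e$ and is totally ramified at these primes. Looking at $v$, we see that $K'\cap L=K$. By Abhyankar's lemma, $LK'/K'$ is unramified.
\end{proof}

\subsection{Function field extensions and their specializations}
In this subsection, $A$ is a finite group with trivial center, generated by $y,x_1,\dots,x_r$ with $r\ge 1$. Let $m$ be the order of $y$, and let $e$ be the least common multiple of the orders of the $x_i$.

\begin{proposition}\label{prop:cover}
There are a number field $F$ with $[F:\Q]\le e\prod_i|x_i^A|$, an $F$-regular $A$-extension $E/F(t)$ and an element $\alpha\in F^\times$ such that:
\begin{itemize}
\item[a)] $E/F(t)$ is unramified outside $0,1,\dots,r,\infty$, and its ramification indices at $1,\dots,r$ divide $e$;
\item[b)] $E$ embeds over $F(t)$ into $F((u))$, where $u^m=\alpha t$.
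\end{itemize}
\end{proposition}
\begin{proof}
Let $\mathcal M$ be the maximal extension of $\overline\Q(t)$ unramified outside $0,1,\dots,r,\infty$, taken inside the field of Puiseux series in $t$ over $\overline\Q$. By Riemann's existence theorem, $\Pi=\Gal(\mathcal M/\overline\Q(t))$ is free profinite on elements $\gamma_0,\dots,\gamma_r$, where $\gamma_i$ generates an inertia group above $t=i$. After a simultaneous conjugation, $\gamma_0$ belongs to the place defined by the Puiseux expansion. Letting $G_\Q$ act on coefficients, we have $\Gal(\mathcal M/\Q(t))=\Pi\rtimes G_\Q$. If $\chi$ is the cyclotomic character and $\sigma\in G_\Q$, then $\sigma\gamma_0\sigma^{-1}=\gamma_0^{\chi(\sigma)}$, and $\sigma\gamma_i\sigma^{-1}$ is conjugate in $\Pi$ to $\gamma_i^{\chi(\sigma)}$ (cf.\ \cite[Chapter I, \S2]{MM}).

Let $\mathcal X$ be the set of epimorphisms $\rho:\Pi\to A$ for which there is an integer $j$ prime to $me$ with $\rho(\gamma_0)=y^j$ and $\rho(\gamma_i)$ conjugate to $x_i^j$ for $1\le i\le r$. Then $|\mathcal X|\le me\prod_i|x_i^A|$. The group $G_\Q$ acts on $\mathcal X$ through its action on $\Pi$, and $\langle y\rangle$ acts by conjugation in $A$. These actions commute, and the second is free because $Z(A)=1$.

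Let $\rho\in\mathcal X$ send $\gamma_0,\dots,\gamma_r$ to $y,x_1,\dots,x_r$, and let $G_F$ be the stabilizer of its $\langle y\rangle$-orbit. Then $[F:\Q]\le |\mathcal X|/m$, as required. For $\sigma\in G_F$ there is a unique $y_\sigma\in\langle y\rangle$ with
\[
\rho(\sigma\gamma\sigma^{-1})=y_\sigma\rho(\gamma)y_\sigma^{-1}\qquad(\gamma\in\Pi).
\]
By uniqueness, $\gamma\sigma\mapsto\rho(\gamma)y_\sigma$ is a continuous homomorphism $\Pi\rtimes G_F\to A$. The fixed field $E$ of its kernel is an $F$-regular $A$-extension satisfying a).

The decomposition group of $E/F(t)$ at $0$ is the image of $\overline{\langle\gamma_0\rangle}\rtimes G_F$. This image is $\langle y\rangle$, which is also the inertia group. The completion of $E$ is therefore totally ramified of degree $m$ over $F((t))$, and so it equals $F((\sqrt[m]{\alpha t}))$ for some $\alpha\in F^\times$.
\end{proof}

Specializing near a branch point, after a substitution $u^m=\alpha t$, is used to control bad primes in \cite{KNS} and in \cite[Lemma 3.3 and Section 4]{K2}. We combine this with a Chevalley--Weil argument (cf.\ \cite{BG}) to get a statement which is uniform in the field of specialization.

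\begin{lemma}\label{lem:spec}
Let $E/F(t)$ be as in Proposition \ref{prop:cover}. There are $t_0\in F^\times$ and an integer $Q\ge2$ with the following property. If $L\supseteq F$ is a number field and $\eta\in O_L^\times$ satisfies $\eta\equiv1\pmod Q$, then $t_0\eta\notin\{0,\dots,r\}$, and the specialization of $EL/L(t)$ at $t=t_0\eta$ is at most tamely ramified at every finite prime, with ramification index dividing $e$.
\end{lemma}
\begin{proof}
Put $P(t)=(t-1)\cdots(t-r)$. By Abhyankar's lemma, the cover defined by $E$ becomes \'etale after pullback to the smooth affine curve $z^e=P(t)$, $t\neq0$, and normalization. Choose an integer $D\ge2$, divisible by $e$, such that $\alpha\in O_F[1/D]^\times$ and such that this \'etale cover extends to a finite \'etale cover of
\begin{equation}\label{eq:model}
\operatorname{Spec} O_F[1/D][t,t^{-1},z]/(z^e-P(t)).
\end{equation}

Let $f(t,X)\in F[t][X]$ be the minimal polynomial of a primitive element of $E/F(t)$ which is integral over $F[t]$. All its roots lie in $F[[u]]$. Being algebraic, these series have a positive radius of convergence at every prime of $F$, by Eisenstein's theorem. Take for $Q$ a power of $D$ so large that, with $t_0=Q^m/\alpha$, the following hold at each prime $v\mid D$ of $F$:
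\begin{itemize}
\item the roots of $f$ converge for $|u|_v\le|Q|_v$;
\item the binomial series $(1+X)^{1/m}$ converges for $|X|_v\le|Q|_v$;
\item neither $P$ nor the discriminant of $f$ has a zero with $0<|t|_v\le|t_0|_v$.
\end{itemize}
The last condition shows that $\tau=t_0\eta$ is not in $\{0,\dots,r\}$ and that $f(\tau,X)$ is separable.

Let $\mathfrak p$ be a finite prime of $L$. If $\mathfrak p\mid D$, then $u_0=Q\eta^{1/m}$ lies in $L_{\mathfrak p}$ and satisfies $u_0^m=\alpha\tau$. Evaluating the roots of $f$ at $u_0$ shows that $f(\tau,X)$ splits over $L_{\mathfrak p}$. So $\mathfrak p$ splits completely in the specialization.

If $\mathfrak p\nmid D$, then $\tau$ is a unit at $\mathfrak p$, and $(\tau,\sqrt[e]{P(\tau)})$ is a point of \eqref{eq:model} which is integral above $\mathfrak p$. The specialization therefore becomes unramified above $\mathfrak p$ over $L(\sqrt[e]{P(\tau)})$. As $\mathfrak p\nmid e$, this field is tame at $\mathfrak p$, with ramification indices dividing $e$.
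\end{proof}

\subsection{Embedding problems}
Let $M$ be an abelian normal subgroup of a finite group $G$, let $K$ be a number field, and let $\varphi:G_K\to G/M$ be a homomorphism. Then $M$ is a $G_K$-module. A \emph{solution} is a homomorphism $\psi:G_K\to G$ lifting $\varphi$. One exists if and only if the \emph{obstruction}, the pullback of the extension class to $H^2(K,M)$, vanishes. In that case all solutions are of the form $c\psi$ for a $1$-cocycle $c$ with values in $M$, and cohomologous cocycles give $M$-conjugate solutions. See \cite[Chapter III, \S5]{NSW}.

Write $M'=\operatorname{Hom}(M,\overline K^\times)$. For a finite set $T$ of primes, let $\Sha^i_T(K,M)$ be the group of classes in $H^i(K,M)$ which vanish at all primes outside $T$, and put $\Sha^i=\Sha^i_\emptyset$. We need the following parts of Poitou--Tate duality (\cite[(8.6.7) and (9.2.2)]{NSW}).

\begin{proposition}\label{prop:PT}\leavevmode
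\begin{itemize}
\item[a)] $\Sha^2(K,M)$ is dual to $\Sha^1(K,M')$, functorially in $M$.
\item[b)] If $\Sha^1_T(K,M')=\Sha^1(K,M')$, then $H^1(K,M)\to\prod_{v\in T}H^1(K_v,M)$ is surjective.
\end{itemize}
\end{proposition}

Let $K_1/K$ be a finite extension. Applying a) to the map $M\to\operatorname{Ind}_{K_1}^K M$ and using Shapiro's lemma, we see that restriction to $K_1$ kills $\Sha^2(K,M)$ as soon as corestriction to $K$ kills $\Sha^1(K_1,M')$.

\subsection{Automorphisms of simple groups}\label{sec:simple}
Constants implied by $\ll$ are absolute. The tables of simple groups give
\begin{equation}\label{eq:out}
|\Out(S)|\le|S|^{1/2}\qquad\text{and}\qquad|\Out(S)|\ll\log|S|
\end{equation}
for every nonabelian finite simple group $S$.

Let $S$ be of Lie type over $\F_q$, and let $\mathbf G$ be the corresponding adjoint algebraic group. For Suzuki and Ree groups we let $q^2$ denote the field size, and we count the Tits group as sporadic. Then $q^{\dim\mathbf G}\ll|\Aut(S)|$. The group $\Out(S)$ is the semidirect product of the group $O$ of outer diagonal automorphisms by the group generated by the field and graph automorphisms. We use its description in \cite[Theorem 2.5.12]{GLS}, together with two further results.

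\begin{theorem}[{Fulman--Garzoni--Guralnick, \cite[Theorem 1.1]{FGG}}]\label{thm:FGG}
Let $S$ be a simple group of Lie type of sufficiently large order, and let $x,y_0\in\Aut(S)$ with $x\ne1$. Then $\langle x,y\rangle=\langle S,x,y_0\rangle$ for some $y\in Sy_0$.
\end{theorem}

\begin{proposition}[{Lawther--Liebeck--Seitz, \cite[Proposition 1.3]{LLS}}]\label{prop:LLS}
Let $S$ be of Lie type, and let $\Phi^+$ be the set of positive roots of $\mathbf G$. The number of involutions in $\Aut(S)$ is $\ll q^{\dim\mathbf G-|\Phi^+|}$.
\end{proposition}

Since $\dim\mathbf G\le3|\Phi^+|$, this number is $\ll|\Aut(S)|^{2/3}$.

\section{Proof of Theorem \ref{thm:general}}

The theorem follows by induction from the next statement. For a nonabelian simple group $S$, let $F_S$ be the field which Proposition \ref{prop:cover} attaches to the fixed generators of $\Aut(S)$. Thus $[F_S:\Q]\le e_Sc_S$.

\begin{proposition}\label{prop:step}
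Let $N$ be a minimal normal subgroup of a finite group $G$, and put $H=G/N$. Let $K$ be a totally imaginary number field with an unramified $H$-extension $L/K$. If $N\cong S^n$ is nonabelian, assume $F_S\subseteq K$. Then some extension of $K$ of degree at most $w(N)$ has an unramified $G$-extension.
\end{proposition}

\begin{proof}[Proof for abelian $N$]
Write $M=N$ and $|M|=p^a$. Let $\varphi:G_K\to H$ be the epimorphism given by $L$, and let $\Theta\le GL_a(p)$ be the image of $G_K$ in $\Aut(M')$. We first note:
\begin{itemize}
\item[$(*)$] A class $\xi\in H^1(K,M')$ which vanishes at almost all primes is inflated from a class in $H^1(\Theta,M')$, and the latter vanishes on every subgroup of $\Theta$ with cyclic Sylow $p$-subgroups.
\end{itemize}
Indeed, on the kernel of $G_K\to\Theta$ the class $\xi$ is a homomorphism, which is trivial by Chebotarev's theorem. So $\xi$ comes from $\Theta$. Each cyclic subgroup of $\Theta$ is a decomposition group at infinitely many primes, and inflation is injective on $H^1$. Hence the class vanishes on cyclic subgroups. Finally, restriction to a Sylow $p$-subgroup is injective.

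\emph{Step 1: Finding a solution.}
At each finite prime, $\varphi$ factors through the unramified quotient $\widehat{\mathbb Z}$, so there is an unramified local solution. The obstruction thus lies in $\Sha^2(K,M)$. If $a\le2$, the Sylow $p$-subgroups of $\Theta$ are cyclic, and $\Sha^2(K,M)=0$ by $(*)$ and Proposition \ref{prop:PT}a).

If $a\ge3$, choose $K_1/K$ of degree $p$ and linearly disjoint from $L(\mu_p)$. Passing to $K_1$ changes neither $H$ nor $\Theta$. By $(*)$, applied over $K_1$, every $\xi\in\Sha^1(K_1,M')$ is inflated from $\Theta$, and hence is the restriction of a class $\xi_0\in H^1(K,M')$. Its corestriction is $p\xi_0=0$. So the obstruction vanishes over $K_1$, and we replace $K$ and $L$ by $K_1$ and $LK_1$. In either case we now have a solution $\psi$.

\emph{Step 2: Making it tame and surjective.}
Let $T$ consist of the primes above $p$ and one further prime $v_0$ which splits completely in $L$. Choose unramified local solutions $\psi_v$ for $v\in T$, with $\psi_{v_0}$ nontrivial. The image of $\psi_{v_0}$ lies in $M$.

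Since $L/K$ is unramified, inertia groups act on $M'$ by scalars. Their images in $\Theta$ have order prime to $p$, so all decomposition groups in $\Theta$ have cyclic Sylow $p$-subgroups. By $(*)$ we get $\Sha^1_T(K,M')=\Sha^1(K,M')$. Proposition \ref{prop:PT}b) now allows us to multiply $\psi$ by a cocycle so that its restriction to each $v\in T$ is $M$-conjugate to $\psi_v$.

The image $U$ of the new solution satisfies $UM=G$ and $U\cap M\ne1$. As $M$ is abelian, $U\cap M$ is normal in $G$, and so $U=G$ by minimality of $M$. The resulting $G$-extension is unramified above $p$, and its inertia groups lie in $M$. It is therefore tame, with ramification indices $1$ or $p$. Lemma \ref{lem:abh} removes the ramification at the cost of a factor $p$.
\end{proof}

\begin{proof}[Proof for $N\cong S^n$ nonabelian]
Put $A=\Aut(S)$, $F=F_S$ and $e=e_S$. The group $H$ permutes the $n$ simple factors of $N$ transitively. Let $W=A^n\rtimes H$ be the corresponding wreath product. Conjugation gives a map $G\to\Aut(N)=A^n\rtimes S_n$. Together with $G\to H$, it defines a homomorphism $G\to W$, which is injective because $Z(N)=1$. Its image has index $|\Out(S)|^n$. It is thus enough to find an unramified $W$-extension of a field of degree $2^ne$ over $K$, and to take the fixed field of $G$.

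Let $E/F(t)$, $t_0$ and $Q$ be as in Proposition \ref{prop:cover} and Lemma \ref{lem:spec}. Define $\eta,s\in F(t)$ by
\begin{equation}\label{eq:unit}
t=t_0\eta,\qquad \eta+\eta^{-1}=2+Q^2s.
\end{equation}
Then $F(t)/F(s)$ is quadratic. If $s$ is specialized to an algebraic integer, then $\eta$ becomes a unit, and $\eta\equiv1\pmod Q$ because $(\eta-1)^2=Q^2s\eta$.

We insert this into the usual construction of wreath products (cf.\ \cite[Chapter 13]{FJ}). Take $n$ copies $E_i\supset F(t_i)\supset F(s_i)$ of these fields. Since $E$ is $F$-regular, $L\otimes_FE_1\otimes_F\dots\otimes_FE_n$ is a domain. Let $\mathcal E$ be its field of fractions. The group $W$ acts faithfully on $\mathcal E$: the subgroup $A^n$ acts on the $E_i$, and $H$ acts on $L$ while permuting the $E_i$. We have
\[
\mathcal E^{A^n}=L(t_1,\dots,t_n),\qquad [\mathcal E^W:L(s_1,\dots,s_n)^H]=2^n.
\]
Let $H_1\le H$ be the stabilizer of the index $1$, let $\omega_1,\dots,\omega_n$ be a $K$-basis of $L^{H_1}$ consisting of algebraic integers, and choose $h_i\in H$ with $h_i(1)=i$. The invertible linear system
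\begin{equation}\label{eq:descent}
s_i=\sum_{j=1}^n h_i(\omega_j)\,b_j\qquad(1\le i\le n)
\end{equation}
defines $H$-invariant elements $b_1,\dots,b_n$. Hence $L(s_1,\dots,s_n)^H=K(b_1,\dots,b_n)$.

By Hilbert's irreducibility theorem, we can specialize $(b_1,\dots,b_n)$ to a point of $O_K^n$, outside any given proper closed subset, such that the finite extension $\mathcal E/K(b_1,\dots,b_n)$ keeps its degree. The fields $\mathcal E^W\subset\mathcal E^{A^n}\subset\mathcal E$ then specialize to number fields $K_1\subset L_1\subset\widetilde L$ with
\[
[K_1:K]=2^n,\qquad L_1=LK_1,\qquad \Gal(\widetilde L/K_1)=W.
\]
Moreover, $\widetilde L$ is the compositum of the specializations of $EL_1/L_1(t)$ at the values $t_0\eta_1,\dots,t_0\eta_n\in L_1$ taken by $t_1,\dots,t_n$.

By \eqref{eq:descent}, the $s_i$ specialize to algebraic integers. By \eqref{eq:unit}, the $\eta_i$ are therefore units congruent to $1$ modulo $Q$, and Lemma \ref{lem:spec} applies to each of them. It follows that $\widetilde L/L_1$ is tame. Its inertia groups are cyclic subgroups of $A^n$ whose projections have order dividing $e$, so they have order dividing $e$ themselves. Since $L_1/K_1$ is unramified, the same holds for $\widetilde L/K_1$. Lemma \ref{lem:abh} completes the proof.
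\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\ell$ be a prime number, and let $K_0$ be the compositum of $k(\sqrt{-\ell})$ with the fields $F_S$ for the nonabelian composition factors $S$ of $G$. Then $[K_0:k]\le2\prod_Se_Sc_S$. Starting from the trivial extension of $K_0$, apply Proposition \ref{prop:step} along a chief series of $G$, from the top down. This gives a field $K\supseteq K_0$ which satisfies the stated bound and has an unramified $G$-extension. A number field contains $\sqrt{-\ell}$ for only finitely many $\ell$, so infinitely many fields $K$ arise.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to choose the generators of $\Aut(S)$ economically.

\begin{proposition}\label{prop:gens}
Let $S$ be a nonabelian finite simple group.
\begin{itemize}
\item[a)] The generators of $\Aut(S)$ can be chosen with $2e_S|\Out(S)|\le|S|^{7/8}$.
\item[b)] For all but finitely many $S$, they can be chosen with $2e_S^2c_S|\Out(S)|\le|S|^{7/8}$.
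\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $S$ is of Lie type. We construct $y_0,x_1,\dots,x_r\in\Aut(S)$ whose images generate $\Out(S)$, where $x_1$ is an involution and $r\le2$, such that
\begin{equation}\label{eq:small}
e^2\prod_i|x_i^S|\ll|\Aut(S)|^{13/15},\qquad e=\operatorname{lcm}_i(\operatorname{ord}x_i).
\end{equation}
Here $x_i^S$ is the orbit of $x_i$ under conjugation by $S$. In Cases 1--3 below we have $r=1$, and \eqref{eq:small} follows from Proposition \ref{prop:LLS}. Let $\phi$ generate the group of field automorphisms.

\emph{Case 1: $S$ is not one of $PSL_n(q)$ $(n\ge3)$, $P\Omega^+_{2n}(q)$ $(n\ge4)$, $E_6(q)$.}
Both $O$ and $\Out(S)/O$ are cyclic. If $O=1$, take any involution $x_1$, and let $y_0$ map to a generator of $\Out(S)$.

If $O\neq1$, then $\Out(S)=O\rtimes\langle\phi\rangle$, and $S$ is not a Suzuki or Ree group. Consider the Chevalley involution $\iota$ of $\mathbf G$, given by $x_{\pm\beta}(z)\mapsto x_{\mp\beta}(-z)$ for the simple roots $\beta$. It commutes with the standard Frobenius maps and graph automorphisms, so it acts on $S$. It inverts the standard maximal torus, so $(h\iota)^2=1$ for every diagonal automorphism $h$. Also $h\iota\ne1$, since it exchanges two opposite unipotent subgroups of $S$. Choose $h$ such that $x_1=h\iota$ maps to $\delta\phi^j$ in $\Out(S)$, for some $j$ and a generator $\delta$ of $O$. Take $y_0=\phi$.

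\emph{Case 2: $S=PSL_n(q)$ with $n\ge3$ and $\gcd(n,q-1)$ odd, or $S=E_6(q)$, or $S=P\Omega^+_{2n}(q)$ with $n\ge5$ and $q$ even.}
Here $O=\langle\delta\rangle$ has odd order. The standard graph involution $x_1$ inverts $\delta$ and commutes with $\phi$. Let $y_0$ map to $\delta\phi$. Then $y_0x_1y_0^{-1}x_1^{-1}$ maps to $\delta^2$, so the images of $x_1$ and $y_0$ generate $\Out(S)$.

\emph{Case 3: $S=P\Omega_8^+(q)$.}
Here $\Out(S)=S_j\times\langle\phi\rangle$ with $j\in\{3,4\}$. A standard graph involution $x_1$ maps to a transposition, say $(1\,2)$. Let $y_0$ map to $((1\,2\cdots j),\phi)$. The conjugates of $(1\,2)$ under the powers of this element generate $S_j$.

\emph{Case 4: $S=PSL_n(q)$ with $n\ge4$ even and $q$ odd.}
Let $\lambda$ generate $\F_q^\times$ and let $J$ be an invertible alternating matrix. Let $x_1$ be the involution $g\mapsto J\,{}^tg^{-1}J^{-1}$, let $x_2$ be conjugation by $\operatorname{diag}(\lambda,1,\dots,1)$, and let $y_0=\phi$. These generate $\Out(S)$, and $e=q-1$. We have
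\begin{align*}
|x_1^S|&\le[SL_n(q):Sp_n(q)]\ll q^{n(n-1)/2-1},\\
|x_2^S|&\le[GL_n(q):GL_1(q)\times GL_{n-1}(q)]\ll q^{2n-2}.
\end{align*}
The left side of \eqref{eq:small} is thus $\ll q^{(n^2+3n-2)/2}$. For $n\ge4$, this exponent is at most $\frac{13}{15}(n^2-1)=\frac{13}{15}\dim\mathbf G$.

\emph{Case 5: $S=P\Omega^+_{2n}(q)$ with $n\ge5$ and $q$ odd.}
Let $x_1$ be the standard graph involution, which is induced by a reflection. Let $x_2$ be induced by the similarity $\operatorname{diag}(\lambda I_n,I_n)$ in the standard hyperbolic basis, and let $y_0=\phi$. The elements $x_2$ and $x_1x_2x_1$ are the values at $\lambda$ of the two half-spin fundamental coweights. These coweights generate the coweight lattice modulo the coroot lattice, so the two elements generate $O$. Again $e=q-1$. Counting lines gives $|x_1^S|\ll q^{2n-1}$, and counting pairs of maximal totally singular subspaces gives $|x_2^S|\ll q^{n(n-1)}$. The left side of \eqref{eq:small} is thus $\ll q^{n^2+n+1}$, and $n^2+n+1\le\frac{13}{15}(2n^2-n)=\frac{13}{15}\dim\mathbf G$.

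We can now prove b). For large $S$ of Lie type, Theorem \ref{thm:FGG} gives $y\in Sy_0$ with $S\le\langle x_1,y\rangle$. Then $y,x_1,\dots,x_r$ generate $\Aut(S)$. Since $|x_i^{\Aut(S)}|\le|\Out(S)|\,|x_i^S|$, we obtain from \eqref{eq:small} and \eqref{eq:out} that
\[
2e_S^2c_S|\Out(S)|\ll|S|^{13/15}(\log|S|)^4.
\]
As $13/15<7/8$, this proves b) for Lie type. For $S=A_n$ with $n$ large, take an $n$-cycle $y$ and a transposition $x_1$ which generate $S_n$; then $e_S=2$ and $c_S=\binom n2$. Only finitely many simple groups remain.

For a), let $S$ be of Lie type, take $y=y_0$, and append all involutions of $S$ to the list $x_1,\dots,x_r$. The involutions generate $S$, so we obtain generators of $\Aut(S)$. We have $e_S=2$ in Cases 1--3 and $e_S=q-1$ in Cases 4 and 5. If $S$ is not of Lie type, then $\Out(S)$ is cyclic (recall that $A_6\cong PSL_2(9)$), and the involutions of $S$ together with one element $y$ give $e_S=2$. In all cases $2e_S\le|S|^{3/8}$, because $|S|\ge60$, and because $|S|\ge q^6$ in Cases 4 and 5. Now a) follows from \eqref{eq:out}.
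\end{proof}

For a finite group $G$, let $\nu(G)$ be the product of the orders of its nonabelian composition factors, counted with multiplicity. Let $a(G)$ be the product of the weights of the abelian factors in a chief series. Each of these weights is at most the order of the factor, so $\nu(G)a(G)\le|G|$. Theorem \ref{thm:main} is therefore contained in the following result.

\begin{theorem}\label{thm:precise}
There is an absolute constant $C$ with the following property. For every number field $k$ and every finite group $G$, infinitely many extensions $K/k$ with
\[
[K:k]\le C\,\nu(G)^{7/8}\,a(G)
\]
have an everywhere unramified Galois extension with group $G$.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the finite set of exceptions in Proposition \ref{prop:gens}b). Choose generators as in a) for $S\in\mathcal S$, and as in b) otherwise. The inequality in a) then holds for all $S$. Put $C=2\prod_{S\in\mathcal S}e_Sc_S$.

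Suppose that $S$ occurs exactly $n\ge1$ times as a composition factor of $G$. Its total contribution to the bound in Theorem \ref{thm:general} is at most
\[
e_Sc_S\,(2e_S|\Out(S)|)^n=\bigl(2e_S^2c_S|\Out(S)|\bigr)\cdot\bigl(2e_S|\Out(S)|\bigr)^{n-1}.
\]
This is at most $|S|^{7n/8}$ if $S\notin\mathcal S$, and at most $e_Sc_S|S|^{7n/8}$ if $S\in\mathcal S$. The abelian chief factors contribute $a(G)$. Multiplying these bounds gives the theorem.
\end{proof}

\begin{remark}
We have not computed $C$, which depends on the threshold in Theorem \ref{thm:FGG}. A weaker bound can be made fully explicit. The group $\Aut(S)$ is always generated by three elements \cite{DL}. For these, $e_S\le|\Aut(S)|$ and $c_S\le|\Aut(S)|^2$, so \eqref{eq:out} gives $2e_S^2c_S|\Out(S)|\le|S|^7$. The proof above then yields $d(G)\le2|G|^7$ for every finite group $G$.
\end{remark}

\begin{remark}
The fields $K$ constructed here need not be Galois over $k$, and for solvable groups the bound $\exp(G)$ from the introduction is often better than ours. A natural next goal is $d(G)\le|G|^{o(1)}$ for all $G$. Our method meets two obstacles there. One is the factor $p$ spent on a chief factor of large prime order $p$. The other is the degree of $F_S$, for which we only have a bound of size about $|S|^{2/3}$ when $S=PSL_2(q)$.
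\end{remark}

\end{document}
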